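\documentclass[a4paper, leqno, 12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adeg}{\widehat{deg}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
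\newcommand{\ow}{\overline{\omega}}
\newcommand{\hF}{h_{\mathrm{F}}}

\title{\textsc{Hyperbolic self-intersection numbers and the minimal height of curves of given gonality}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
Let $X$ be a curve over $\Qb$ of genus $g\geq 2$ and gonality $\gamma$. We prove that its stable Faltings height is at least $\frac{\gamma+1}{12\gamma}\,g\log(g/\gamma^{16})-Cg$, with $C$ an absolute constant, and that the coefficient $\frac{\gamma+1}{12\gamma}$ is optimal for every $\gamma$. In particular the least height of a hyperelliptic curve of genus $g$ is $\frac18 g\log g+O(g)$, and curves of height $O(g)$ have gonality at least a power of $g$. The lower bound comes from an inequality for the arithmetic self-intersection of the dualizing sheaf with its hyperbolic metric. For $n$-pointed curves of fixed genus we show that this number is at least $\frac12 n\log n-O(n)$, uniformly in the curve, the points and the number field.
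\end{abstract}

\tableofcontents

\section{Introduction}
Let $K$ be a number field and $(\XX\to\Spec\OO_K;\sigma_1,\ldots,\sigma_n)$ a pointed stable curve of genus $g$, with smooth generic fiber $X$. Put $D=\sigma_1+\ldots+\sigma_n$ and $\chi=2g-2+n$. The complete hyperbolic metrics on the Riemann surfaces attached to $X\setminus D$ make $\omega_{\XX/\OO_K}(D)$ a singular hermitian line bundle. By Bost \cite{Bost} and K\"uhn \cite{Kuhn} it has an arithmetic self-intersection number. We divide this number by $[K:\QQ]$ and denote the result by $\omega_{\hyp}^2$.

Freixas i Montplet \cite{Freixas} proved arithmetic Riemann-Roch and Hilbert-Samuel formulae in this setting. They show that $\omega_{\hyp}^2$ governs the determinants of cohomology, among them the Faltings height, and the size of integral cusp forms of large weight. To use them one needs to know how large $\omega_{\hyp}^2$ is. Its positivity is a hypothesis in \cite[Sec. 7]{Freixas}, verified there in genus $0$ outside a finite set depending on $K$ and $n$.

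This article gives lower bounds that are independent of the number field and grow faster than $\chi$. Recall that the gonality of $X$ is the least degree of a non-constant map $X_{\Qb}\to\PP^1$.

\begin{theoremA}
There is an absolute constant $C$ with the following properties.\\
i. Every pointed stable curve as above satisfies
\[
\omega_{\hyp}^2\geq\frac12\,\chi\log\frac{\chi}{g+1}-C\chi .
\]
ii. If $n=0$ and $X$ has gonality $\gamma$, then
\[
\omega_{\hyp}^2\geq\frac{\gamma+1}{2\gamma}\,\chi\log^{+}\frac{\chi}{\gamma^{16}}-C\chi .
\]
\end{theoremA}

The second item is an arithmetic counterpart of the Yang-Yau inequality \cite{YY}. There a pencil of small degree forces a small eigenvalue of the laplacian; here it forces a large height. Its leading coefficient is the best possible for every $\gamma$. This follows from (\ref{eq:noether}) and the next theorem, in which $m(g,\gamma)$ is the infimum of the stable Faltings heights $\hF(X)$ of the curves over $\Qb$ of genus $g$ and gonality at most $\gamma$.

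\begin{theoremB}
There is an absolute constant $C$ such that, for all $g,\gamma\geq2$:\\
i. we have
\[
m(g,\gamma)\geq\frac{\gamma+1}{12\gamma}\,g\log^{+}\frac{g}{\gamma^{16}}-Cg ;
\]
ii. if $2g=(\gamma-1)(N-2)$ for a multiple $N$ of $\gamma$, then
\[
m(g,\gamma)\leq\frac{\gamma+1}{12\gamma}\,g\log g+g\log\gamma+Cg .
\]
In particular $m(g,2)=\frac18g\log g+O(g)$ for all $g$, and for every $\gamma\geq 2$
\[
\liminf_{g\to\infty}\frac{m(g,\gamma)}{g\log g}=\frac{\gamma+1}{12\gamma}.
\]
\end{theoremB}

No assumption is made on the monodromy of the pencil or on the reduction of the curve. The coefficient stays above $1/12$ as $\gamma$ grows, so the bound is superlinear as long as $\gamma\leq g^{1/16-\varepsilon}$.

For Theorem A we estimate in two ways the height of the ramification divisor of a map $f:X\to\PP^1$. The Hodge index theorem bounds it from below. The section $df$ and the logarithmic Hardy-Littlewood-Sobolev inequality bound it from above, up to a term $T(f)$, the height of the curve $X\times_{\PP^1}X$. This term is the main difficulty. For Galois covers it is negligible. In general it cannot be bounded in terms of $X$ and $\deg f$, because pencils may move in families. We prove an arithmetic rigidity statement of Castelnuovo-Severi type (Theorem \ref{thm:pencil}): $T(f)$ is a small fraction of the self-intersection number, unless $f$ factors through a curve of small genus. In the remaining case a small differential on that curve replaces $df$. The extremal curves of Theorem B are cyclic covers of the line, branched at the images of torsion points of an elliptic curve.

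Let us compare with earlier work. Bost's inequality $\hF\geq-Cg$ holds for all abelian varieties (see \cite{GR}). The closest results are due to Wilms \cite{Wilms2}. From lower bounds for the Zhang-Kawazumi invariant, he proves that the normalized self-intersection of the admissible dualizing sheaf exceeds $\frac12g-\frac{13}{10}\log g$ for all curves, and $\frac12g\log g-\frac{17}{50}g$ for hyperelliptic curves. He also draws consequences involving the Faltings height. We therefore claim no novelty for the lower bound in Theorem B when $\gamma=2$; in that case the new point is the matching upper bound. We know of no earlier superlinear bound valid for all curves of a given gonality $\gamma\geq3$. The curves $y^2=x^{2g+1}-1$, whose heights are computed in \cite{Wilms1}, have $\hF\sim\frac14g\log g$, twice the minimum. Maps to a fixed curve were used to bound Arakelov invariants from \emph{above} by K\"uhn \cite{Kuhn2} and Javanpeykar \cite{Jav}. Our use of the Hodge index theorem with local Green functions follows ideas of Faltings \cite{Faltings} and Bost \cite{Bost}. The auxiliary section of Section \ref{sec:pencils} is modelled on those of Vojta \cite{Vojta} and Bombieri \cite{Bombieri}.

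Two points are left open. We do not know whether $\gamma^{16}$ can be replaced by $\gamma$; we prove this only for Galois covers (Remark \ref{rem:galois}). Also, for $\gamma\geq3$ the upper bound is proven only for $g$ in an arithmetic progression.

Section \ref{sec:conv} fixes the notations and lists the results we quote. Section \ref{sec:ram} estimates heights of ramification divisors, and Section \ref{sec:pencils} bounds $T(f)$. The extremal curves are built in Section \ref{sec:cyclic}. Theorems A and B are proven in Section \ref{sec:proofs}, and Section \ref{sec:app} contains applications. The appendix gives an elementary bound for the Selberg zeta function.

\section{Conventions and notations}\label{sec:conv}

\paragraph{Constants and places.} The letter $C$ denotes a positive absolute constant, which may change from line to line. The absolute values $|\cdot|_v$ of $K$ extend the usual ones of $\QQ$. Every sum over places carries the weights $[K_v:\QQ_v]/[K:\QQ]$, which we do not write. Arithmetic degrees and intersection numbers are divided by $[K:\QQ]$. All our invariants are then unchanged by finite extensions of $K$, and we make such extensions freely.

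\paragraph{Metrized line bundles.} A metrized line bundle on a curve over $K$ is given by a line bundle on some model, with smooth hermitian metrics at the archimedean places. It is \emph{nef} if it is relatively nef, its curvature forms are non-negative, and all algebraic points have non-negative height. Nefness is preserved by pull-back, and the product of two nef bundles is non-negative \cite{Zhang}. By the Hodge index theorem \cite{Faltings}, \cite{Bost}, we have $\overline{M}^2\leq0$ whenever $M$ has degree $0$.

\paragraph{Smoothing the hyperbolic metric.} Let $dA$ be the hyperbolic area form. We normalize $\|\cdot\|_{\hyp}$ as in \cite{Freixas}. Each cusp has a standard coordinate $z$ such that, with $y=-\log|z|$, the regions $y>2\pi$ are embedded and disjoint, and $\|dz/z\|_{\hyp}=\sqrt2\,y$. Fix a smooth concave function $\psi(y)\leq\log y$, equal to $\log y$ for $y\leq7$ and constant for $y\geq8$. Let $\ow$ be $\omega_{\XX/\OO_K}(D)$ with the hyperbolic metric modified near the cusps by $\|dz/z\|=\sqrt2\,e^{\psi(y)}$. This metric is smooth, and
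\begin{equation}\label{eq:metric}
\|\cdot\|\leq\|\cdot\|_{\hyp},\qquad 0\leq c_1(\ow)\leq C\,dA .
\end{equation}
The modification changes the self-intersection by the same convergent integral at each cusp. Since $n\leq3\chi$, we have $|\ow^2-\omega^2_{\hyp}|\leq C\chi$. For $n=0$ nothing is modified.

\paragraph{Heights.} Write $h$ for the height attached to $\ow$, extended linearly to divisors. By the residue isomorphism, $h(\sigma_i)$ is an absolute constant. For $v$ archimedean put $\mu_v=c_1(\ow)/\chi$. For $v$ finite, let $\mu_v$ give mass $\deg(\omega(D)|_E)/\chi$ to the generic point $\xi_E$ of each component $E$ of the fiber of $\XX$. We assume these components geometrically irreducible. All the $\mu_v$ are probability measures. If $\overline M$ is a metrized line bundle and $s\neq0$ is a section of $M$, then
\begin{equation}\label{eq:ind1}
h(\dv s)=\ow\cdot\overline M+\chi\sum_v\int\log\|s\|_v\,d\mu_v .
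\end{equation}
For an irreducible curve $\Gamma\subset X\times X$, let $h(\Gamma)$ be the number $p_1^*\ow\cdot p_2^*\ow$, computed on the normalization of $\Gamma$. Extend it linearly to divisors. If $s\neq0$ is a section of $M\boxtimes M$, then
\begin{equation}\label{eq:ind2}
h(\dv s)=2\chi\;\ow\cdot\overline M+\chi^2\sum_v\iint\log\|s\|_v\,d\mu_v\,d\mu_v .
\end{equation}
Here the pair $(\xi_E,\xi_{E'})$ stands for the generic point of $E\times E'$. Both identities are cases of the induction formula for heights \cite[Sec. 3.2]{BGS}.

\paragraph{Hermitian vector bundles.} Let $V$ be a hermitian vector bundle over $\OO_K$ of rank $r\geq1$ and slope $\widehat\mu(V)=\adeg V/r$. Zhang's theorem on successive minima \cite[Th. 5.2]{Zhang} gives the absolute Siegel lemma: there is a non-zero $u\in V\otimes\Qb$ with
\begin{equation}\label{eq:siegel}
\sum_v\log\|u\|_v\leq-\widehat\mu(V)+\tfrac12\log r+1 .
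\end{equation}
The stable Faltings height $\hF(Y)$ of a curve of genus $g_Y\geq1$ is the degree of the module of invariant differentials on the semi-abelian N\'eron model of its jacobian. The norm is given by $\frac{i}{2\pi}\int_Y\alpha\wedge\overline\alpha$. For $g_Y\geq2$ this module is $H^0(\YY,\omega)$, where $\YY$ is the stable model. Bost's inequality \cite[Appendice]{GR} states that $\hF(Y)\geq-Cg_Y$.

\paragraph{Riemann-Roch and Hilbert-Samuel formulae.} For $n=0$, let $Z_v(s)$ be the Selberg zeta function of $X_v(\CC)$, and let $\delta\geq0$ be the arithmetic degree of the divisor of singular fibers. The case $k=n=0$ of \cite[Th. A]{Freixas}, which goes back to Deligne and Gillet-Soul\'e, gives
\begin{equation}\label{eq:arr}
\Big|12\hF(X)+6\sum_{v\mid\infty}\log Z_v'(1)-\omega_{\hyp}^2-\delta\Big|\leq Cg .
\end{equation}
For any fixed pointed stable curve, \cite[Th. B]{Freixas} gives
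\begin{equation}\label{eq:hs}
\widehat\mu\big(H^0(\XX,\omega^{k+1}(kD))_{L^2}\big)=\frac{k}{2\chi}\,\omega^2_{\hyp}+O(\log k)\quad\text{as }k\to\infty .
\end{equation}

\section{Heights of ramification divisors}\label{sec:ram}
We write $R_f$ for the ramification divisor of a non-constant map $f$. The three lemmas below use no property of the archimedean metrics other than (\ref{eq:metric}).

\subsection{Upper bounds}
\begin{lemma}\label{lem:diff}
Let $\pi:X\to Y$ be a non-constant map to a curve of genus $g_Y\geq1$. There is a non-zero regular differential $\alpha$ on $Y$ such that $\pi^*\alpha$, seen as a section of $\omega(D)$, satisfies
\[
h(\dv\pi^*\alpha)\leq\ow^2-\frac\chi2\log\frac{\chi}{g_Y\deg\pi}+C\chi .
\]
\end{lemma}
\begin{proof}
By Bost's inequality and (\ref{eq:siegel}) there is $\alpha\neq0$ with $\sum_v\log\|\alpha\|_v\leq\frac12\log g_Y+C$. The map from $X$ to the jacobian of $Y$ extends to a map from the smooth locus of $\XX$ to the N\'eron model. Hence $\|\pi^*\alpha\|_v(\xi_E)\leq\|\alpha\|_v$ at the finite places. At an archimedean place, (\ref{eq:metric}) gives $\|\pi^*\alpha\|^2\mu_v\leq C\chi^{-1}\pi^*(i\alpha\wedge\overline\alpha)$. By Jensen's inequality,
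\[
\int\log\|\pi^*\alpha\|_v\,d\mu_v\leq\log\|\alpha\|_v+\frac12\log\frac{\deg\pi}{\chi}+C .
\]
We conclude by (\ref{eq:ind1}).
\end{proof}

\begin{definition}
The \emph{height of the pencil} $f:X\to\PP^1$ is $T(f)=\chi^{-1}h(X\times_{\PP^1}X)$.
\end{definition}

\begin{lemma}\label{lem:wronskian}
If $f:X\to\PP^1$ has degree $\gamma\geq1$, then
\[
h(R_f+D)\leq\ow^2+T(f)-\frac\chi2\log\frac\chi\gamma+C\chi .
\]
\end{lemma}
\begin{proof}
Let $\overline M$ be the pull-back of $\OO(1)$, with its standard model and the Fubini-Study metric. Let $s_0,s_1$ be the sections of $M$ defining $f$. Consider
\[
W=s_0\,ds_1-s_1\,ds_0\in H^0(\omega(D)\otimes M^2),\qquad s=s_0\boxtimes s_1-s_1\boxtimes s_0 .
\]
Their divisors are $R_f+D$ and $X\times_{\PP^1}X$. Eliminating $\ow\cdot\overline M$ between (\ref{eq:ind1}) and (\ref{eq:ind2}), we get $h(R_f+D)=\ow^2+T(f)+\chi\sum_vI_v$, where
\[
I_v=\int\log\|W\|_v\,d\mu_v-\iint\log\|s\|_v\,d\mu_v\,d\mu_v .
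\]

\emph{Finite places.} We claim that $\|W\|(\xi_E)\leq\|s\|(\xi_E,\xi_{E'})$ for all $E,E'$, so that $I_v\leq0$. Both sides are invariant under $\mathrm{GL}_2(\OO_v)$. The projective line over the residue field has at least three points, so we may assume that $f$ is integral at $\xi_E$ and at $\xi_{E'}$. The two sides are then the norms of $df$ and of $p_1^*f-p_2^*f$. The scheme $\XX\times\XX$ is smooth at the generic point of $E\times E'$. There we can write $p_1^*f-p_2^*f=\varpi^au$, with $u$ a unit and $\varpi$ a uniformizer of $\OO_v$. Differentiating along the first factor shows that $\varpi^a$ divides $df$, as claimed.

\emph{Archimedean places.} Let $\nu$ be the Fubini-Study probability measure and write $f_*\mu_v=\varrho\,\nu$. The density $\varrho$ lies in $L^p$ for some $p>1$. By (\ref{eq:metric}) we have $\|W\|^2\mu_v\leq C\chi^{-1}f^*\nu$. Jensen's inequality yields
\[
\int\log\big(\|W\|^2\cdot\varrho\circ f\big)\,d\mu_v\leq\log\Big(\frac C\chi\int\varrho\circ f\;f^*\nu\Big)=\log\frac{C\gamma}{\chi}.
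\]
The left hand side is $2\int\log\|W\|\,d\mu_v+\int\varrho\log\varrho\,d\nu$. Let $[z,w]$ be the chordal distance. The logarithmic Hardy-Littlewood-Sobolev inequality on the sphere \cite{CL}, \cite{Beckner} states that
\[
\int\varrho\log\varrho\,d\nu\geq-2\iint\log[z,w]\,\varrho(z)\varrho(w)\,d\nu\,d\nu-C .
\]
As $\|s\|(x,x')=[f(x),f(x')]$, we obtain $I_v\leq\frac12\log(\gamma/\chi)+C$.
\end{proof}

\subsection{Lower bounds}
\begin{lemma}\label{lem:hodge}
Let $Z=\sum m_jx_j$ be an effective divisor of degree $\rho\chi$, the $x_j$ being distinct points of $X\setminus D$. Then
\[
\rho^2\,\ow^2\leq\sum_j(2\rho+m_j)\,m_j\,\big(h(x_j)+C\big).
\]
\end{lemma}
\begin{proof}
Fix a radial function $G\geq0$ on the unit disc, vanishing for $|w|\geq\frac12$, such that $G+\log|w|$ is smooth and subharmonic. For $x\in X\setminus D$ and $v\mid\infty$, uniformize $(X\setminus D)_v(\CC)$ by the disc, with $0$ above $x$. Let $g_x$ be obtained by summing $G$ over the fibers of this covering. Let $\widehat x$ be the section defined by $x$ on the minimal desingularization of $\XX$, with the metric $\|1\|=e^{-g_x}$ on $\OO(x)$. Both $g_x$ and the curvature form $\eta_x$ are non-negative.

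For $x\neq x'$, the number $\widehat x\cdot\widehat x'$ is the sum of the finite intersections and of the terms $g_x(x')+\int g_{x'}\eta_x$. It is thus non-negative. Next, $\widehat x\cdot\ow=h(x)+\sum_{v\mid\infty}\int g_x\,c_1(\ow)$. Unfolding the integral and using (\ref{eq:metric}), we find $\widehat x\cdot\ow\leq h(x)+C$.

Finally, by adjunction, the element of residue $1$ in the fiber at $x$ of $\omega(D)\otimes\OO(x)$ is integral. Its archimedean norms are at most $C$, by (\ref{eq:metric}) and because $g_x\geq G$ on the disc. Hence $\adeg\OO(\widehat x)|_x\geq-h(x)-C$. Adding the non-negative terms $\int g_x\eta_x$ gives $\widehat x^{\,2}\geq-h(x)-C$.

The lemma follows by expanding $\big(\sum m_j\widehat x_j-\rho\,\ow\big)^2\leq0$.
\end{proof}

\begin{proposition}\label{prop:nef}
If $g\geq1$, then $\ow^2\geq-C\chi$ and $h(x)\geq-C$ for all $x\in X(\Qb)$.
\end{proposition}
\begin{proof}
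Lemma \ref{lem:hodge} with $Z=x\notin D$ gives
\begin{equation}\label{eq:point}
h(x)\geq\frac{\ow^2}{\chi(\chi+2)}-C .
\end{equation}
The points of $D$ have bounded height, so it suffices to prove the first assertion. We may assume $\ow^2<0$, and then (\ref{eq:point}) holds for all $x$. Apply Lemma \ref{lem:diff} to the identity map, and note that $g\leq\chi$. The divisor of $\alpha$ is effective of degree $\chi$. Therefore $\ow^2/(\chi+2)\leq\ow^2+C\chi$, whence $\ow^2\geq-C\chi$.
\end{proof}

\paragraph{Normalization.} From here on, whenever $g\geq1$, we multiply the archimedean metrics of $\ow$ by $e^{-C_0}$. Here $C_0>0$ is an absolute constant, the same for all curves. This adds $C_0$ to the heights of points and $2C_0\chi$ to $\ow^2$. By Proposition \ref{prop:nef} we can fix $C_0$ so that
\[
\ow\ \text{is nef},\qquad b:=\ow^2/\chi\geq1 .
\]
We keep the symbols $\ow$, $h$, $T$ for the rescaled objects. The three lemmas remain valid, since (\ref{eq:metric}) still holds. We still have $|\ow^2-\omega^2_{\hyp}|\leq C\chi$. All effective divisors on $X$ and on $X\times X$ now have non-negative height.

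Suppose $n=0$. Let $\pi:X\to Y$ have ramification indices at most $e$, and suppose $\deg R_\pi=\rho\chi$ with $0<\rho\leq2$. Lemma \ref{lem:hodge} gives
\begin{equation}\label{eq:lowerR}
\frac{h(R_\pi)}{\chi}\geq\frac{\rho^2}{2\rho+e-1}\,b-C .
\end{equation}

\begin{corollary}\label{cor:key}
Suppose $n=0$. If $f:X\to\PP^1$ has degree $\gamma\leq\chi/2$ and ramification indices at most $e$, then
\[
\frac{e}{e+1}\,b+\frac{T(f)}{\chi}\geq\frac12\log\frac\chi\gamma-C .
\]
\end{corollary}
\begin{proof}
Here $\rho=1+2\gamma/\chi\in[1,2]$. The coefficient of $b$ in (\ref{eq:lowerR}) increases with $\rho$, so it is at least $1/(e+1)$. Combine this with Lemma \ref{lem:wronskian}.
\end{proof}

\begin{remark}\label{rem:galois}
If $f$ is Galois, then $X\times_{\PP^1}X$ is a union of $\gamma$ graphs of automorphisms, so $T(f)=\gamma b$. Since $(\gamma/\chi)\log(\chi/\gamma)$ is bounded, the corollary gives $b\geq\frac{e+1}{2e}\log(\chi/\gamma)-C$.
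\end{remark}

\section{Heights of pencils}\label{sec:pencils}
In this section there are no marked points. For a curve $Y$ of genus at least $2$ we write $\ow_Y$, $\chi_Y$, $b_Y$ for the objects defined above. A map of curves is \emph{primitive} if it has degree at least $2$ and the extension of geometric function fields has no proper intermediate field.

\begin{theorem}\label{thm:pencil}
Let $f=\phi\circ\pi$ have degree $\gamma$, where $\pi:X\to Y$ is arbitrary and $\phi:Y\to\PP^1$ is primitive. If $\chi_Y\geq(4\gamma)^3$, then
\[
T(f)\leq C\,\gamma^4\,\chi_Y^{-1/3}\;\ow_X^2 .
\]
\end{theorem}

The proof occupies the rest of the section. We put $t=\lfloor\chi_Y^{1/3}\rfloor$ and $d=\deg\phi$, so that $t\geq4d\geq8$. The diagonal of $Y\times Y$ is denoted by $\Delta$.

\subsection{An auxiliary section}
\begin{lemma}\label{lem:aux}
For $m$ large there is a non-zero section $\sigma$ of $\omega_Y^m\boxtimes\omega_Y^m$ with
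\[
\dv\sigma\geq mt\,\Delta,\qquad h(\dv\sigma)\leq C\,m\,\chi_Y^2\,b_Y .
\]
\end{lemma}
\begin{proof}
Let $\YY$ be the stable model. Give $H^0(\YY,\omega^m)$ the $L^2$ norms defined by $\ow_Y$ and $\mu_v$, and let $V$ be its tensor square. Then $\rk V\sim m^2\chi_Y^2$. By (\ref{eq:hs}) we have $\widehat\mu(V)=mb_Y+O(\log m)$, so $\adeg V\geq0$ for large $m$. Let $V_j\subset V$ be the saturated submodule of sections vanishing to order at least $j$ along $\Delta$. Taking the leading coefficient defines an injection
\[
J_j:V_j/V_{j+1}\longrightarrow H^0(\YY,\omega^{2m+j}).
\]
Indeed, the leading coefficient is integral on the smooth locus of $\YY$, hence on $\YY$ by normality.

At an archimedean place, apply Cauchy's inequalities on discs of a fixed radius in the universal cover. They give $\sup\|J_ju\|\leq C_Y\,C^{m+j}\|u\|$, where $C_Y$ depends on $Y$ but not on $m$ or $j$. For $u\neq0$ we have $h(\dv J_ju)\geq0$. Then (\ref{eq:ind1}) shows that
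\[
\sum_v\log\|u\|_v\geq-(2m+j)(b_Y+C)-\log C_Y .
\]
This holds over every extension of $K$. Let $j<mt$, so that $2m+j\leq2mt$. By (\ref{eq:siegel}), for large $m$ each non-zero quotient satisfies
\[
\widehat\mu(V_j/V_{j+1})\leq C\,mt\,b_Y,\qquad \rk(V_j/V_{j+1})\leq 2mt\,\chi_Y .
\]
The corank of $V_{mt}$ is therefore at most $2m^2t^2\chi_Y\leq\frac14m^2\chi_Y^2$, and
\[
\adeg V_{mt}\geq-C\,m^3t^3\chi_Y\,b_Y\geq-C\,m^3\chi_Y^2\,b_Y .
\]
So $\widehat\mu(V_{mt})\geq-Cmb_Y$. By (\ref{eq:siegel}) there is a non-zero $\sigma\in V_{mt}\otimes\Qb$ with $\sum_v\log\|\sigma\|_v\leq Cmb_Y$. Jensen's inequality and (\ref{eq:ind2}) give the bound for $h(\dv\sigma)$.
\end{proof}

\begin{proposition}\label{prop:comp}
Some irreducible component $\Gamma\neq\Delta$ of $Y\times_{\PP^1}Y$ satisfies $h(\Gamma)\leq C\,d\,\chi_Y^2\,b_Y/t$.
\end{proposition}
\begin{proof}
The two projections of a component $\Gamma$ have the same degree $\nu_\Gamma$. Summing over the components other than $\Delta$, we have
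\[
\sum\nu_\Gamma=d-1,\qquad\sum\Gamma\cdot\Delta=2d-\Delta^2=2d+\chi_Y .
\]
Choose $\Gamma$ with $\Gamma\cdot\Delta\geq\nu\chi_Y/d$, where $\nu=\nu_\Gamma$. The adjunction and Hurwitz formulae give $\Gamma^2+2\nu\chi_Y\geq\nu\chi_Y$, that is, $\Gamma^2\geq-\nu\chi_Y$.

Let $k$ be the multiplicity of $\Gamma$ in $\dv\sigma$. The divisor $\dv\sigma-mt\Delta-k\Gamma$ is effective and does not contain $\Gamma$. Intersecting it with $\Gamma$ gives
\[
0\leq2m\nu\chi_Y-mt\,\nu\chi_Y/d+k\,\nu\chi_Y .
\]
Thus $k\geq mt/d-2m\geq mt/(2d)$. Heights of effective divisors are non-negative, so $k\,h(\Gamma)\leq h(\dv\sigma)$. We conclude by Lemma \ref{lem:aux}.
\end{proof}

\subsection{Propagation by the monodromy group}
\begin{lemma}\label{lem:schwarz}
We have $\ow_X\cdot\pi^*\ow_Y\leq\ow_X^2$.
\end{lemma}
\begin{proof}
Since $h(R_\pi)\geq0$, by (\ref{eq:ind1}) it suffices to show that the section $d\pi$ of $\ow_X\otimes\pi^*\ow_Y^{-1}$ has norm at most $1$ on the support of every $\mu_v$. At the archimedean places this is the Schwarz-Pick lemma. At a finite place, $\pi$ extends to a map $\Spec\OO_{\XX,\xi_E}\to\YY$. Locally for the \'etale topology, $\omega_{\YY/\OO_K}$ is generated by $du$ or $du/u$, for a regular function $u$. The pull-back of $u$ is a unit times $\varpi^a$, with $a\geq0$. Hence the pull-backs of $du$ and $du/u$ are integral.
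\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Let $Z\to\PP^1$ be the Galois closure of $f$, with group $G$. Let $p:Z\to X$ be the projection and $q=\pi\circ p$. On $Z$ consider the nef $\QQ$-line bundles of degree one
\[
A=\frac{p^*\ow_X}{\chi_X\deg p},\qquad B=\frac{q^*\ow_Y}{\chi_Y\deg q}.
\]
Put $\langle U,V\rangle=|G|\;U\cdot V$. For classes of degree one put $\delta(U,V)^2=-\langle U-V,U-V\rangle$. By the Hodge index theorem $\delta$ is a pseudo-distance, and it is $G$-invariant. If $U$ and $V$ are nef, then
\begin{equation}\label{eq:three}
2\langle U,V\rangle=\langle U,U\rangle+\langle V,V\rangle+\delta(U,V)^2
\end{equation}
is a sum of three non-negative terms.

We have $\deg q=|G|/d$. The projection formula and Lemma \ref{lem:schwarz} give
\[
\langle B,B\rangle=\frac{d\,b_Y}{\chi_Y},\qquad\langle A,B\rangle=\frac{d\;\ow_X\cdot\pi^*\ow_Y}{\chi_X\chi_Y}\leq\frac{d\,b_X}{\chi_Y}.
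\]
By (\ref{eq:three}) it follows that
\begin{equation}\label{eq:AB}
b_Y\leq2b_X,\qquad\langle A,A\rangle+\delta(A,B)^2\leq2d\,b_X/\chi_Y .
\end{equation}

Let $H\subset G$ be the group of $q$. The function $\ell(w)=\delta(B,w^*B)$ on $G$ is subadditive, invariant under inversion, and zero on $H$. The component $\Gamma$ of Proposition \ref{prop:comp} is the image of $(q,q\circ u):Z\to Y\times Y$ for some $u\notin H$. This map has degree $\deg q/\nu_\Gamma$ onto $\Gamma$. Therefore
\[
\ell(u)^2\leq2\langle B,u^*B\rangle=\frac{2d\,h(\Gamma)}{\nu_\Gamma\,\chi_Y^2}\leq\frac{C\,d^2\,b_X}{t}.
\]
As $\phi$ is primitive, $H$ is a maximal subgroup of index $d$. So $H$ and $u$ generate $G$, and every $w\in G$ is a product of elements of $H$ and of at most $d-1$ factors $u^{\pm1}$. Hence $\ell(w)\leq d\,\ell(u)$. With (\ref{eq:AB}) and the triangle inequality we obtain
\[
\delta(A,w^*A)^2\leq C\,d^4\,b_X/t\qquad\text{for all }w\in G .
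\]
Finally, $\sum_{w\in G}(p,p\circ w)_*[Z]=(\deg p)^2\,[X\times_{\PP^1}X]$. Taking heights and using (\ref{eq:three}), we find
\[
\frac{T(f)}{\chi_X}=\frac1{|G|}\sum_{w\in G}\langle A,w^*A\rangle=\langle A,A\rangle+\frac1{2|G|}\sum_{w\in G}\delta(A,w^*A)^2\leq\frac{C\,d^4\,b_X}{t}.
\]
Since $d\leq\gamma$, the theorem follows.
\end{proof}

\section{Cyclic covers of small height}\label{sec:cyclic}
\begin{theorem}\label{thm:cyclic}
Let $\gamma\geq2$ and let $N$ be a multiple of $\gamma$ such that $g=(\gamma-1)(N-2)/2\geq2$. There is a separable polynomial $F\in\Qb[x]$ of degree $N$ for which the curve $X:y^\gamma=F(x)$, of genus $g$, satisfies
\[
\hF(X)\leq\frac{\gamma+1}{12\gamma}\,g\log g+g\log\gamma+Cg .
\]
\end{theorem}

\subsection{The branch points}
Let $E$ be the elliptic curve $w^2+axw+w=x^3$, with $a^3=28$. Its discriminant is $a^3-27=1$. We use the following properties of its N\'eron functions $\lambda_v$ \cite[Ch. VI]{Silverman}. At every place,
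\begin{equation}\label{eq:neron}
\log|x(P)-x(P')|_v=2\lambda_v(P)+2\lambda_v(P')-\lambda_v(P+P')-\lambda_v(P-P').
\end{equation}
For $v$ finite, $\lambda_v=\frac12\log^+|x|_v$. For $v$ archimedean, $\lambda_v$ is bounded below and has mean zero for the Haar measure. It differs by a bounded function from $-\log$ of the distance to the origin. For a torsion point $P\neq0$ we have $\sum_v\lambda_v(P)=0$.

Let $v$ be finite. Gauss' lemma, applied to the division polynomials, gives
\begin{equation}\label{eq:distr}
\sum_{0\neq P\in E[2^k]}\lambda_v(P)=-k\log|2|_v .
\end{equation}
Doubling does not increase the absolute value of the parameter of the formal group. Together with the case $k=1$, this shows that $\lambda_v(P)\leq-\log|2|_v$ for all non-zero $P\in E[2^\infty]$.

\begin{construction}
Fix a point $P_0$ of order $15$. Write $N=\sum_kN_k4^k$ with $0\leq N_k\leq3$. Let $\Sigma\subset P_0+E[2^\infty]$ be a disjoint union consisting of $N_k$ cosets of $E[2^k]$ for each $k$. Define $F(x)=\prod_{P\in\Sigma}(x-x(P))$.
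\end{construction}

For $P,P'\in\Sigma$, the orders of $P$ and $P+P'$ are divisible by $15$. So these points are non-zero and lie in no kernel of reduction. Thus $F$ is separable and its roots are algebraic integers. Moreover
\begin{equation}\label{eq:archzero}
\sum_{v\mid\infty}\lambda_v(P)=0\qquad\text{for }P\in\Sigma .
\end{equation}
At a finite place, (\ref{eq:neron}) reduces to $\log|x(P)-x(P')|_v=-\lambda_v(P-P')$. Hence distinct roots $\beta,\beta'$ of $F$ satisfy $|2|_v\leq|\beta-\beta'|_v\leq1$. Put $D_v=\sum_\beta\log|F'(\beta)|_v\leq0$. Keeping only the pairs of points in the same coset and using (\ref{eq:distr}), we get
\begin{equation}\label{eq:disc}
\sum_{v\nmid\infty}D_v\leq-\sum_kN_k4^k\,k\log2\leq-\frac N2\log N+CN .
\end{equation}

\subsection{Local estimates}
The regular differentials on $X$ are the forms
\[
\alpha=\sum_{j=1}^{\gamma-1}A_j(x)\,\frac{dx}{y^j},\qquad\deg A_j<d_j:=\frac{jN}{\gamma}-1 .
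\]
Let $\Omega$ be the exterior product of the $g=\sum d_j$ forms $x^i\,dx/y^j$, $0\leq i<d_j$. Then $\hF(X)=-\sum_v\log\|\Omega\|_v$, where the finite norms come from the stable model $\XX$.

\begin{lemma}\label{lem:fin}
For $v$ finite,
\[
-\log\|\Omega\|_v\leq\sum_j\Big(\frac{j\,d_j}{2\gamma N}\,D_v-d_j\log|2\gamma|_v\Big).
\]
\end{lemma}
\begin{proof}
Let $\alpha$ be a section of $\omega_{\XX/\OO_K}$ over $\OO_v$. We first show that for every root $\beta$,
\begin{equation}\label{eq:values}
|A_j(\beta)|_v\leq|2\gamma|_v^{-1}\,|F'(\beta)|_v^{j/\gamma}.
\end{equation}
Let $\mathcal P$ be the smooth model of $\PP^1$ with coordinate $(x-\beta)/2$, and let $\xi$ be the generic point of its special fiber. The other roots are at distance at least $|2|_v$ from $\beta$, so $|F|(\xi)=|2F'(\beta)|_v$. After a finite extension, choose a constant $c$ with $|c|_v=|2F'(\beta)|_v^{j/\gamma}$. Choose also a semistable model $\XX'$ of $X$ that maps to $\XX$ and to $\mathcal P$ \cite{Liu}. Then $\alpha$ is a section of the dualizing sheaf of $\XX'$. Above $\xi$ the map $\XX'\to\mathcal P$ is finite and flat, and $y^j/c$ is integral. Hence the trace of $y^j\alpha/c$, which is $\gamma A_j\,dx/c$, is integral at $\xi$. This means $|2\gamma|_v\,|A_j|(\xi)\leq|c|_v$, which implies (\ref{eq:values}).

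Fix $j$ and put $d=d_j$. The polynomials of degree less than $d$ satisfying (\ref{eq:values}) for all $\beta$ form a lattice. Let $\theta_j$ be the determinant of a basis of this lattice with respect to the monomials. By what we have just proven, $-\log\|\Omega\|_v\leq\sum_j\log|\theta_j|_v$. Evaluate the basis on a set $S$ of $d$ roots. The Vandermonde formula gives
\[
\log|\theta_j|_v+\sum_{\{\beta,\beta'\}\subset S}\log|\beta-\beta'|_v\leq\frac j\gamma\sum_{\beta\in S}\log|F'(\beta)|_v-d\log|2\gamma|_v .
\]
Averaging over all such $S$, we find
\[
\log|\theta_j|_v\leq\frac dN\Big(\frac j\gamma-\frac{d-1}{2(N-1)}\Big)D_v-d\log|2\gamma|_v .
\]
The lemma follows, because $D_v\leq0$ and $(d-1)/(N-1)\leq j/\gamma$.
\end{proof}

\begin{lemma}\label{lem:arch}
For $v$ archimedean,
\[
-\log\|\Omega\|_v\leq\sum_jd_j\Big(\frac14\log N+C+\frac{2j}{\gamma}\sum_{P\in\Sigma}\lambda_v(P)\Big).
\]
\end{lemma}
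\begin{proof}
Forms with different indices $j$ are orthogonal. Fix $j$ with $d=d_j\geq1$. The Gram determinant of the forms $x^i\,dx/y^j$ is
\[
\mathcal G_j=\frac{(\gamma/\pi)^d}{d!}\int_{\CC^d}\prod_{i\neq k}|x_i-x_k|\,\prod_i|F(x_i)|^{-2j/\gamma}\,d^2x_i .
\]
We bound it from below by confining each variable to its own cell, as is usual for Coulomb gases. Pull the integral back by the double cover $x:E(\CC)\to\PP^1(\CC)$. The measure $d^2x$ becomes $\Phi\,dP$, where $dP$ is the Haar probability measure and $\log\Phi$ is integrable. Partition the torus $E(\CC)$ into sets $U_1,\ldots,U_d$ of measure $1/d$ and diameter at most $Cd^{-1/2}$. Keep only the $d!$ disjoint permutations of $U_1\times\ldots\times U_d$. Let $a_{ik}$ be the mean of $\log|x(P)-x(P')|$ over $U_i\times U_k$. Jensen's inequality gives
\[
\log\mathcal G_j\geq-d\log d-Cd+\sum_{i\neq k}a_{ik}-\frac{2jd}{\gamma}\int\log|F(x(P))|\,dP .
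\]
By (\ref{eq:neron}) the last integral equals $2\sum_{P\in\Sigma}\lambda_v(P)$, and $\sum_{i,k}a_{ik}=0$. The same formula gives
\[
a_{ii}\leq4d\int_{U_i}\lambda_v\,dP-\frac12\log d+C .
\]
Hence $\sum_{i\neq k}a_{ik}=-\sum_ia_{ii}\geq\frac d2\log d-Cd$. It remains to use $-\log\|\Omega\|_v=-\frac12\sum_j\log\mathcal G_j$ and $d\leq N$. The constants are absolute because $E$ is fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Sum the two lemmas over all places. By (\ref{eq:archzero}) and (\ref{eq:disc}),
\[
\hF(X)\leq\frac14\log N\;\sum_jd_j\Big(1-\frac j\gamma\Big)+g\log\gamma+Cg .
\]
We have $N\leq2g+2$, and
\[
\sum_jd_j\Big(1-\frac j\gamma\Big)=N\,\frac{\gamma^2-1}{6\gamma}-\frac{\gamma-1}{2}\leq(N-2)\,\frac{\gamma^2-1}{6\gamma}=\frac{\gamma+1}{3\gamma}\,g .\qedhere
\]
\end{proof}

\section{Self-intersection numbers and Faltings heights}\label{sec:proofs}
\begin{proof}[Proof of Theorem A]
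It suffices to prove the bounds for $\ow^2$ in place of $\omega^2_{\hyp}$.

\textit{i}. For $g\geq1$, apply Lemma \ref{lem:diff} to the identity map and use $h(\dv\alpha)\geq0$. For $g=0$, apply Lemma \ref{lem:wronskian} to an isomorphism $f:X\to\PP^1$. Then $R_f=0$, $T(f)=\ow^2/\chi$ and $h(D)\geq-C\chi$. We get $(1+1/\chi)\,\ow^2\geq\frac\chi2\log\chi-C\chi$, which implies the claim.

\textit{ii}. Put
\[
Q=\gamma^{15}\chi^{1/(\gamma+2)},\qquad\epsilon=\gamma Q/\chi=\gamma^{16}\chi^{-(\gamma+1)/(\gamma+2)} .
\]
Since $b\geq1$ and $(\log\gamma)/\gamma$ is bounded, it is enough to show that
\begin{equation}\label{eq:goal}
b\geq\frac{\gamma+2}{2\gamma}\log\frac1\epsilon-C .
\end{equation}
As $\gamma\geq2$, we may assume $b\leq\log(1/\epsilon)$. Then $\epsilon<1$, $\epsilon b\leq1$, $b\leq\log\chi$ and $\gamma^{16}\leq\chi$.

Let $f:X\to\PP^1$ have degree $\gamma$. Factor it as $\phi\circ\pi$, with $\pi:X\to Y$ and $\phi:Y\to\PP^1$ primitive. Then $\deg\pi\leq\gamma/2$. Since $\gamma$ is the gonality, $Y$ has genus $g_Y\geq1$.

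\emph{Case 1: $g_Y\leq Q$.} We have $\dv\pi^*\alpha\geq R_\pi$ in Lemma \ref{lem:diff}, so
\[
h(R_\pi)/\chi\leq b-\tfrac12\log(1/\epsilon)+C .
\]
By the Hurwitz formula, $\deg R_\pi=\rho\chi$ with $1-\epsilon\leq\rho\leq1$. The ramification indices of $\pi$ are at most $\gamma/2$. So (\ref{eq:lowerR}) and $\epsilon b\leq1$ give
\[
\frac{h(R_\pi)}{\chi}\geq\frac{2(1-\epsilon)^2}{\gamma+2}\,b-C\geq\frac{2b}{\gamma+2}-C .
\]
Together these two estimates yield (\ref{eq:goal}).

\emph{Case 2: $g_Y>Q$.} Now $\chi_Y\geq Q\geq(4\gamma)^3$, so Theorem \ref{thm:pencil} applies:
\[
\frac{T(f)}{\chi}\leq C\,\gamma^4Q^{-1/3}\log\chi=C\,\frac{\log\chi}{\gamma}\,\exp\Big(-\frac{\log\chi}{3(\gamma+2)}\Big)\leq C .
\]
Corollary \ref{cor:key} with $e=\gamma$ gives $b\geq\frac{\gamma+1}{2\gamma}\log(\chi/\gamma)-C$. This implies (\ref{eq:goal}).
\end{proof}

\begin{proof}[Proof of Theorem B]
By (\ref{eq:arr}) and Lemma \ref{lem:selberg}, every curve of genus $g\geq2$ satisfies
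\begin{equation}\label{eq:noether}
12\,\hF(X)\geq\omega_{\hyp}^2-Cg .
\end{equation}
The function $\frac{\gamma+1}{\gamma}\log^+(g/\gamma^{16})$ does not increase with $\gamma$, and $\chi=2g-2\geq g$. The first item now follows from Theorem A \textit{ii}. The second item is Theorem \ref{thm:cyclic}. For $\gamma=2$ it applies to every $g$, with $N=2g+2$.
\end{proof}

\section{Applications to gonality and to cusp forms}\label{sec:app}
Read backwards, Theorem B bounds the gonality in terms of the height. In particular, an upper bound on both $\gamma$ and $\hF/g$ bounds the genus.

\begin{corollary}
Let $X$ be a curve over $\Qb$ of genus $g\geq2$ and gonality $\gamma$, and let $A$ be a real number.\\
i. If $\hF(X)\leq Ag$, then $\gamma\geq C^{-1}e^{-3A/4}\,g^{1/16}$.\\
ii. Suppose that the jacobian of $X$ has an isogeny of degree $M$ to a product of elliptic curves of Faltings heights at most $A$. Then
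\[
\log M\geq\frac{\gamma+1}{6\gamma}\,g\log^+\frac{g}{\gamma^{16}}-(2A+C)g .
\]
\end{corollary}
\begin{proof}
In the first case Theorem B gives $\log(g/\gamma^{16})\leq12A+C$. In the second case Faltings' isogeny inequality gives $\hF(X)\leq Ag+\frac12\log M$, and we apply Theorem B again.
\end{proof}

We return to the pointed curves of genus $0$ considered in \cite[Sec. 7]{Freixas}. For large $n$ the exceptional set allowed there is empty, whatever the number field, and the cusp forms can be taken much smaller.

\begin{corollary}
Let $p_1,\ldots,p_n$ be $n\geq3$ distinct points of $\PP^1(K)$, and let $(\XX,D)$ be their stable model. For all large $k$ there is a non-zero $s\in H^0(\XX,\omega^{k+1}(kD))$ such that
\[
\|s\|_{L^2,v}\leq\big(C\,n^{-1/4}\big)^k\qquad\text{for all }v\mid\infty .
\]
Moreover $\omega^2_{\hyp}>0$ as soon as $n$ exceeds an absolute constant.
\end{corollary}
\begin{proof}
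The last assertion is immediate from Theorem A \textit{i}. By that theorem and (\ref{eq:hs}), the slope of the lattice is at least $k(\frac14\log n-C)$ for large $k$. Its rank is $O(k)$. Minkowski's first theorem gives a non-zero vector whose archimedean norms are all $O(\sqrt k\,e^{-\widehat\mu})$. The implied constants do not depend on $k$, so for large $k$ they are absorbed by enlarging $C$.
\end{proof}

\section{Appendix}
The following estimate is elementary. We prove it because we need the constant to be absolute.

\begin{lemma}\label{lem:selberg}
The Selberg zeta function of a compact hyperbolic surface of genus $g$ satisfies $\log Z'(1)\leq Cg$.
\end{lemma}
\begin{proof}
Let $\zeta(s)$ be the spectral zeta function of the laplacian. By \cite{Sarnak}, $\log Z'(1)=-\zeta'(0)+c\,(g-1)$ for an absolute constant $c$. Let $\Theta(t)$ be the trace of the heat kernel, and $k(t)$ the value on the diagonal of the heat kernel of the hyperbolic plane. The heat kernel of the surface is the sum of the translates of that of the plane. Hence $\Theta_0(t)=\Theta(t)-4\pi(g-1)k(t)$ is non-negative, and it is exponentially small as $t\to0$. Splitting the Mellin transform at $t=1$ gives
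\[
\zeta'(0)=\int_0^1\Theta_0(t)\,\frac{dt}{t}+\int_1^\infty(\Theta(t)-1)\,\frac{dt}{t}+c'g+c'',
\]
with $c'$ and $c''$ absolute. Both integrals are non-negative.
\end{proof}

\end{document}
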